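\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\vs}{\langle v_*\rangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title[Partial and eventual regularity for the Landau equation]{Partial and eventual regularity for the Landau equation with large planar initial data}
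\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spatially inhomogeneous Landau equation with moderately soft potentials, for solutions that depend periodically on one space variable. For any initial data with finite entropy and moments, which may be large, unbounded, and contain vacuum, we construct a global renormalized solution that is $C^\infty$ outside a closed set of space-time points of measure zero. After a finite time there are no singular points at all, and the solution converges to a Maxwellian together with all of its derivatives. No bound on the hydrodynamic quantities is assumed. The main tool is an $\eps$-regularity theorem, proved by a De Giorgi iteration in which conservation of momentum replaces the upper bound on the diffusion matrix.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns \emph{planar} solutions of the Landau equation, which have three velocity variables and one space variable. The unknown $f(t,x,v)\ge0$ is defined on $\R_+\times\T\times\R^3$, with $\T=\R/\mathbb Z$, and solves
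\begin{equation}\label{e:landau}
\cT f:=(\partial_t+v_1\partial_x)f=Q(f,f),\qquad Q(g,f)=\nabla_v\cdot(\bar a^g\nabla_vf-\bar b^gf)=\tr(\bar a^gD_v^2f)+\bar c^gf.
\end{equation}
With $a(z)=|z|^\gamma(|z|^2I-z\otimes z)$, the coefficients are the velocity convolutions
\[
\bar a^g=a*g,\qquad \bar b^g=-2(|z|^\gamma z)*g,\qquad \bar c^g=2(3+\gamma)|z|^\gamma*g.
\]
Throughout, the potential is \emph{moderately soft}: $\gamma\in(-2,0)$. Writing $z=v-v_*$ and $f_*=f(t,x,v_*)$, the entropy dissipation at $(t,x)$ is
\[
D(f)=\frac12\iint ff_*\,\big|a(z)^{1/2}(\nabla\log f-\nabla\log f_*)\big|^2\dd v\dd v_*.
\]

There are two existence theories for large data. Henderson--Snelson--Tarfulea \cite{HST} construct classical solutions from bounded data for a short time. Villani \cite{V} constructs renormalized solutions with a defect measure for all time, but, as noted in \cite{HST}, their regularity is not understood. For the Navier--Stokes equations the corresponding gap is narrowed by two classical theorems: there are global weak solutions that are smooth for large times (Leray \cite{Ler}) and smooth off a closed null set (see Caffarelli--Kohn--Nirenberg \cite{CKN}). We prove both statements for \eqref{e:landau}.

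\subsection{Main results}

The following notion of solution is essentially that of \cite{V,AV}. In it, $Q(f,g)$ stands for the distribution $\partial_{v_iv_j}(\bar a^f_{ij}g)-2\nabla_v\cdot(\bar b^fg)$.

\begin{definition}\label{d:ren}
A \emph{renormalized solution with defect measure} is a weakly continuous curve $f(t)\ge0$ in $L^1(\T\times\R^3)$, with constant mass and bounded energy, such that
$\int f(t)\log f(t)+\int_0^t\!\int_\T D(f)\le\int f(0)\log f(0)$ and such that, for every $\delta>0$, $H_\delta=f/(1+\delta f)$ satisfies
\begin{equation}\label{e:ren}
\cT H_\delta\ge Q(f,H_\delta)-\delta\bar c^fH_\delta^2+2\delta(1+\delta f)^{-3}\nabla_vf\cdot\bar a^f\nabla_vf.
\end{equation}
\end{definition}

For the solution below, $\nabla_vf$ exists classically almost everywhere, and this is how $D(f)$ and the last term of \eqref{e:ren} are understood.

\begin{theorem}\label{t:main}
Let $\gamma\in(-2,0)$. Let $f_{\rm in}\ge0$ be nonzero, with
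\[
\int_{\T\times\R^3}f_{\rm in}\big(\vv^k+|\log f_{\rm in}|\big)\dd x\dd v<\infty\qquad\text{for every }k.
\]
Then there is a global renormalized solution with defect measure $f$, with $f(0)=f_{\rm in}$, such that:
\begin{enumerate}
\item[(i)] {\bf (Partial regularity)} There is a relatively closed set $\Sigma\subset(0,\infty)\times\T$ of Lebesgue measure zero such that $f$ is a $C^\infty$ solution of \eqref{e:landau} on $\Sigma^c\times\R^3$. All its derivatives decay faster than any power of $\vv$, locally uniformly in $\Sigma^c$.
\item[(ii)] {\bf (Eventual regularity)} There is $T_*<\infty$ such that $\Sigma\subset(0,T_*]\times\T$.
\item[(iii)] {\bf (Relaxation)} Let $\mu$ be the Maxwellian with the mass, momentum, and energy of $f_{\rm in}$. For every $k$ and every derivative $\partial$ of any order, $\|\vv^k\partial(f(t)-\mu)\|_{L^\infty}\to0$ as $t\to\infty$.
\item[(iv)] {\bf (Moments and conservation)} For every $k$, $\sup_{t\ge0}\int\vv^kf(t)\dd x\dd v<\infty$. The local conservation laws of mass, momentum, and energy hold on $(0,\infty)\times\T$.
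\end{enumerate}
\end{theorem}

If $f_{\rm in}$ is smooth, positive, and rapidly decaying, then $f$ agrees with the classical solution of \cite{HST} as long as the latter exists. So that solution can be continued through any singularities it may form, and it relaxes to equilibrium whether or not it forms them.

We do not prove that $\Sigma$ is empty or that $f$ is unique, and the time $T_*$ is not explicit. The proof uses both the planar symmetry and the condition $\gamma>-2$.

Parts (i) and (ii) come from a single local criterion. Let $S_r=(-r,r)^2$, and, given $(t_0,x_0)$, let $f_\tau(t,x,v)=f(t_0+\tau t,x_0+\tau x,v)$.

\begin{theorem}\label{t:eps}
There are $\eta,\tau_0>0$ and $s,N\ge4$, depending only on $\gamma$, with the following property. Let $\tau\le\tau_0$ and $t_0>4\tau$. Let $f$ be a smooth, positive, rapidly decaying solution of \eqref{e:landau}, or one of the approximate solutions $f^n$ of Section \ref{s:approx} with $n\ge\tau^{-3}$. Suppose that
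\begin{equation}\label{e:hyp}
\int_{S_4}\Big(D(f_\tau)+\int\vv^sf_\tau\dd v\Big)\dd t\dd x\le\tau^{-\eta},\qquad \big|\{f_\tau<\tau^\eta\}\cap(S_4\times B_2)\big|\le\tau^N.
\end{equation}
Then $\frac12\tau^\eta\1_{B_1}(v)\le f_\tau\le\tau^{-2}\vv^{-8}$ on $S_1\times\R^3$.
\end{theorem}

\subsection{Conditional regularity}

For $\gamma\in(-2,0)$, solutions stay smooth as long as their mass and energy densities are bounded uniformly in $(t,x)$. This follows from the work of Golse--Imbert--Mouhot--Vasseur \cite{GIMV}, Cameron--Silvestre--Snelson \cite{CSS}, Henderson--Snelson \cite{HS}, and \cite{HST}. Golding--Henderson--Silvestre \cite{GHS} recently gave another criterion, $\vv^{3+\gamma}f\in L^1_tL^\infty_{x,v}$. The convergence theory of Desvillettes--Villani \cite{DV} assumes bounds that are uniform in time as well. All of these hypotheses are pointwise in $x$, and none is known to hold for large data. The hypotheses \eqref{e:hyp} are integral ones, and we verify them at almost every point and at all large times.

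Planar symmetry does not remove the supercritical character of the problem. The equation is invariant under $f\mapsto\tau^{-1}V^{-3-\gamma}f(t/\tau,x/(V\tau),v/V)$, which multiplies the mass by $V^{1-\gamma}$. Cold structures ($V\to0$) are therefore invisible to the conserved quantities.

\subsection{Related work}

Global smooth solutions are known in perturbative regimes, for instance near a Maxwellian \cite{Guo} and near vacuum \cite{Luk}. For large data they are known in the homogeneous case \cite{GS} and for the Landau--Fermi--Dirac equation \cite{GH}, where the Pauli principle provides an $L^\infty$ bound. For $\gamma\in(\sqrt3,2]$, singularities do form in three space dimensions \cite{BCG}.

Partial regularity in time for the \emph{homogeneous} Landau--Coulomb equation was proved by Golse--Gualdani--Imbert--Vasseur \cite{GGIV}. We share with that work, and with \cite{Vas}, the idea of proving partial regularity by De Giorgi's method. To our knowledge, there is no earlier theorem of partial or eventual regularity for the inhomogeneous equation with large data.

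Our basic tool is the interaction functional of Bony \cite{Bony}. It has been applied to cutoff Boltzmann equations in one space dimension by Cercignani \cite{Cer}, Biryuk--Craig--Panferov \cite{BCP}, and Wynter \cite{Wyn}, and to the BGK equation by Choi--Song \cite{CS}. It is also the one-dimensional case of Serre's compensated integrability \cite{Ser}. The control of Fisher information by $D(f)$ goes back to Desvillettes \cite{Des}.

\subsection{Proof ideas}

\subsubsection{Approximation and moments} We run the local solutions of \cite{HST} and periodically discard the part of $f$ above $n\vv^{-8}$. The entropy pays for the discarded mass, which is $O(1/\log n)$ over all time. Moments can grow only through collisions between particles of comparable speed. We bound these by the geometric mean of the entropy dissipation and Bony's functional, localized to a dyadic shell of velocities.

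\subsubsection{$\eps$-regularity} Without a bound on the density, $\bar a^f$ is unbounded and the De Giorgi theory of \cite{GIMV} does not apply. However, the unbounded part of $\bar a^f$ is generated by the excess $g$ of $f$ over a barrier, and $Q(g,g)$ conserves mass and momentum. So $g$ satisfies approximate conservation laws from which the dangerous term is absent. Bony's functional, applied to $g$, then gives an estimate that is quadratic in the size of $g$. This supplies the superlinear gain. The deficit of $f$ below a small level is treated in the same iteration, in order to keep $\bar a^f$ elliptic.

\subsubsection{Vacuum} The first condition in \eqref{e:hyp} holds almost everywhere by differentiation of measures. The second is a strong quantitative form of positivity. We obtain it by running an iteration of weak Harnack type twice, at two different scales.

\subsection{Notation}

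We write $\vv=\sqrt{1+|v|^2}$, $\phi=\vv^{-8}$, $\xi=f/\phi$, and $g\wedge h=\min(g,h)$. Coefficients without a superscript are those of $f$, and $|e|_{\bar a}^2=e\cdot\bar ae$. Balls $B_r$ and cubes $\square_R=[-R,R]^3$ lie in velocity space. An integral with no differential is taken in all variables of the integrand; if its domain is a set of points $(t,x)$, all velocities are included. A cutoff is a smooth, compactly supported function with values in $[0,1]$. We write $A\lesssim B$ for $A\le CB$, where $C$ never depends on $n$ or $\tau$.

\subsection{Outline}

Section \ref{s:approx} contains the approximation scheme and the basic estimates. Moments are bounded in Section \ref{s:mom}, and Theorem \ref{t:eps} is proved in Section \ref{s:eps}. In Section \ref{s:vac} we verify \eqref{e:hyp} almost everywhere, and in Section \ref{s:end} we prove Theorem \ref{t:main}. Appendix \ref{s:app} collects inequalities in the velocity variable.

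\section{Approximate solutions}\label{s:approx}

\subsection{Construction}

We use the following case of \cite[Theorems 1.2--1.4, Lemmas 2.3 and 2.5, Proposition 3.1]{HST}. If $f_0$ is positive, Lipschitz, rapidly decaying, and $f_0\le n\phi$, then \eqref{e:landau} has a unique solution on $[0,c/n]$, where $c=c(\gamma)$. It is continuous and rapidly decaying up to $t=0$. For $t>0$ it is smooth, has rapidly decaying derivatives, and is bounded below by $c_1(t)\exp(-|v|^{2-\gamma}/c_1(t))$. These results are stated for $x\in\R^3$; periodicity and planar symmetry are preserved by uniqueness.

Choose positive Schwartz functions $f^n_{\rm in}\le n\phi$ that converge to $f_{\rm in}$ in $L^1(\vv^k)$ for every $k$, with converging entropies. (If $f_{\rm in}$ is such a function, take $f^n_{\rm in}=f_{\rm in}$.) Define $f^n$ by solving \eqref{e:landau} between the times $t_j=jc/n$ and restarting from $f^n(t_j)=f^n(t_j-)\wedge n\phi$. Then
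\[
\cT f^n=Q(f^n,f^n)-\fm^n,\qquad \fm^n=\sum_{j\ge1}\delta_{t_j}\,(f^n(t_j-)-n\phi)_+\ge0.
\]
Since $y\log y-y'\log y'\ge(y-y')\log y'$ for $y\ge y'$, we have
\begin{equation}\label{e:entropy}
\int f^n(t)\log f^n(t)+\int_0^t\!\int_\T D(f^n)+\int_{(0,t]}\log(n\phi)\dd\fm^n\le\int f^n_{\rm in}\log f^n_{\rm in}.
\end{equation}
Together with the balance of mass and energy, this gives
\begin{equation}\label{e:basic}
\sup_{t}\int f^n(t)\big(\vv^2+|\log f^n(t)|\big)+\int_0^\infty\!\!\int_\T D(f^n)+\int\big(\vv^2+\log n\big)\dd\fm^n\le C(f_{\rm in}).
\end{equation}
We take $n$ so large that at most half of the mass is ever removed. Until Section \ref{s:vac} we drop the index $n$.

\subsection{The interaction estimate}

For $j=0,1$, let $\mathsf r_j(G)=\int v_1^j\,\cT G\dd v$, a distribution in $(t,x)$. For $G\ge0$ with compact support in $(t,x)\in\R^2$ and $\vv^2G\in L^1$, define
\[
\|G\|_*=\|G\|_{L^1}+|\mathsf r_0(G)|(\R^2)+|\mathsf r_1(G)|(\R^2),
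\]
where $|\cdot|$ is the total variation.

\begin{lemma}\label{l:bony}
For $G,G'$ as above, $\displaystyle\int GG'_*\,z_1^2\dd v\dd v_*\dd x\dd t\lesssim\|G\|_*\|G'\|_*$.
\end{lemma}

\begin{proof}
By mollification and Fatou's lemma, we may assume smoothness in $(t,x)$. Let $p_j=\int v_1^jG\dd v$, so that $\partial_tp_j+\partial_xp_{j+1}=\mathsf r_j$. Integrating over half-planes gives $\int p_0\dd x\le\|G\|_*$ and $\int p_2\dd t\le\|G\|_*$. Since $p_2\ge0$, integrating over a quadrant then gives $|\int_{-\infty}^xp_1|\le2\|G\|_*$. The same holds for $G'$. The time derivative of
\[
\int_{x_*<x}G(t,x,v)\,G'(t,x_*,v_*)\,z_1\dd v\dd v_*\dd x\dd x_*
\]
equals $\int GG'_*z_1^2\dd v\dd v_*\dd x$ plus four terms. Each pairs $\mathsf r_j$ of one function with a primitive of $p_{1-j}$ of the other. Integrate in $t$.
\end{proof}

By Lemma \ref{l:spread}(a), if $E\subset\R^2$ and, for each $(t,x)\in E$, $G'\ge1/4$ on a subset of $B_\varrho$ of measure $m$, then
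\begin{equation}\label{e:thin}
\int_EG\le C_\varrho\,m^{-3}\|G\|_*\|G'\|_*.
\end{equation}

We also need a version on the torus. Fix a time interval $I$. For functions of $v$, set
\[
\mathsf m(\varphi)=\sup_{t\in I}\int f(t)|\varphi|,\qquad \mathsf t(\varphi)=|\mathsf r_0(\varphi f)|(I\times\T),\qquad \cI(w,w')=\int_{I\times\T}ff_*\,ww'_*\,z_1^2.
\]
Let $\tilde\cI(w,w')$ be defined like $\cI$, but with $f_*$ replaced by its average in $x$. Repeat the computation above with $\1_{x_*<x}$ replaced by $k(x-x_*)$, where $k$ is bounded and periodic and $k'=\delta_0-1$. This gives
\begin{equation}\label{e:torus}
|\cI(w,w')-\tilde\cI(w,w')|\lesssim\sum_{j=0,1}\Big(\mathsf m(wv_1^j)\,(\mathsf m+\mathsf t)(w'v_1^{1-j})+\mathsf t(wv_1^j)\,\mathsf m(w'v_1^{1-j})\Big).
\end{equation}
Here and below, an atom of $\fm$ at the left endpoint of $I$ is not counted.

\subsection{Truncations}

In this subsection $f$ stands for $f_\tau$, with $\tau\le1$, so that $\cT f=\tau Q(f,f)-\fm$. Let $\zeta(t,x)$ be a cutoff, and define
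\[
\cC[h]=\int|z|^\gamma\vs^2h_*\dd v_*,\qquad \cA=\int\big(|z|^{\gamma+1}+|z|^{\gamma+2}\big)f_*\dd v_*.
\]
We have $\cC[\phi]\lesssim1$. On any fixed ball $B_\varrho$, we have $\cA\lesssim\cC[f]$ and $\int_{B_\varrho}\cC[h]\dd v\lesssim\int\vv^2h\dd v$.

\begin{lemma}\label{l:upper}
Let $\beta\in C^{1,1}([0,\infty))$ be convex, with $\beta(0)=\beta'(0)=0$ and $\beta'(\infty)=1$. Let $g=\phi\beta(\xi)$ and $h=f-g=\phi\int_0^\infty(\xi\wedge\ell)\beta''(\ell)\dd\ell$. Then
\[
\|\zeta g\|_*+\tau\int\zeta\phi\beta''(\xi)|\nabla_v\xi|_{\bar a}^2\lesssim\int(\zeta+|\nabla\zeta|)\vv^3g+\tau\int\zeta\vv^2f\beta'(\xi)\,\cC[h].
\]
\end{lemma}

\begin{proof}
Let $q=f\beta'(\xi)-g$, so that $0\le q\le h$. The non-divergence form of $Q$ gives
\[
\cT g=\tau Q(g,g)+\tau Q(h,g)+\tau\frac q\phi Q(f,\phi)-\nu,
\]
where the measure $\nu$ is the sum of $\tau\phi\beta''|\nabla_v\xi|^2_{\bar a}$ and a nonnegative contribution from $\fm$. Test with $\varphi\in\{1,v_1,\vv^2\}$. The term $Q(g,g)$ drops out. Let $\mathcal K(g,h)=\int\vv^2g\,\cC[h]\dd v$, which is symmetric. Since $|z|\lesssim\vv\vs$,
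\[
\Big|\int Q(h,g)\varphi\dd v\Big|+\int\frac q\phi|Q(f,\phi)\varphi|\dd v\lesssim\mathcal K(g,h)+\mathcal K(q,h)+\mathcal K(q,g)\le2\mathcal K(g+q,h).
\]
The test function $\zeta\vv^2$ therefore bounds $\int\zeta\vv^2\dd\nu$ by the right-hand side of the lemma. The choices $\varphi=1,v_1$ then bound $\mathsf r_0(\zeta g)$ and $\mathsf r_1(\zeta g)$.
\end{proof}

\begin{lemma}\label{l:lower}
Let $p,\theta,\lambda\in(0,1]$, and let $\chi(v)$ be a cutoff supported in a ball $B_\varrho$ on which $n\phi\ge1$. Let $W=(\theta-(f/\lambda)^p)_+$ and $d=\zeta\chi^2W^2$, and define
\[
\cU=\|d\|_*+\tau\int\zeta\Big(|\nabla_v(\chi W)|_{\bar a}^2+\frac1p\chi^2W|\nabla_vW|_{\bar a}^2+\bar c\chi^2W^2\Big).
\]
Then, with a constant depending only on $\gamma$ and $\varrho$,
\[
\cU\lesssim\int(\zeta+|\nabla\zeta|)\chi^2W^2+\tau\|\chi\|_{C^2}^2\int\zeta\1_{\supp\chi}W^2\cA.
\]
\end{lemma}

\begin{proof}
The restarts do not change $W$ on $B_\varrho$. Between them, $F=(f/\lambda)^p$ satisfies $\cT F\ge\tau\tr(\bar aD_v^2F)+\tau\frac{1-p}{pF}|\nabla_vF|^2_{\bar a}$. Since $F\le1$ where $W>0$,
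\begin{equation}\label{e:W}
\cT W^2=\tau Q(f,W^2)-\nu,\qquad \nu\ge\tau(1+W/p)|\nabla_vW|^2_{\bar a}+\tau\bar cW^2.
\end{equation}
For $j=0,1$ we have $|\int Q(f,W^2)\chi^2v_1^j\dd v|\lesssim\|\chi\|^2_{C^2}\int_{\supp\chi}W^2\cA\dd v$, and $\int W^2|\nabla\chi|^2_{\bar a}\dd v$ obeys the same bound. Testing with $\zeta\chi^2$ bounds $\int\zeta\chi^2\dd\nu$, and we conclude as before.
\end{proof}

\subsection{Smoothness of bounded solutions}

\begin{lemma}\label{l:smooth}
Let $f$ be a weak solution of \eqref{e:landau} in $S\times\R^3$, with $S$ an open square and $\nabla_vf\in L^2_{\rm loc}$. Suppose $\lambda\1_{B_1}\le f\le K\phi$ and $\int_S\vv^kf\le M_k$ for all $k$. Then, for every $S'\Subset S$, every $k$, and every derivative $\partial$, $\vv^k\partial f$ is bounded on $S'\times\R^3$ in terms of these data.
\end{lemma}

\begin{proof}
This is the known regularity theory, which uses only interior estimates. The mass density is bounded above and below in $S$, and the energy and entropy densities are bounded. Around a point with velocity $v_0$, apply the linear change of variables of \cite[Lemma 4.1]{CSS} and a kinetic dilation by $r=c\langle v_0\rangle^{-2}$. The resulting cylinder projects into $S$. In it the equation is uniformly elliptic, independently of $v_0$, with bounded drift and zeroth-order coefficient $O(r^2)$.

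By \cite[Theorem 3]{GIMV}, the $C^\alpha$ norm of the transformed solution in the half cylinder is at most $C(\|f\|_{L^2}+r^2\|f\|_{L^\infty})$. The $L^2$ norm decays faster than any power of $\langle v_0\rangle$, by the moment bounds. Iterating on shrinking squares, the same is true of $f$ and its local H\"older norms. The coefficients are then H\"older continuous with polynomial growth. The iteration of interior Schauder estimates in \cite[Section 3]{HS}, which loses finitely many powers of $\vv$ at each step (see also \cite[Theorem 1.2(iii)]{HST}), bounds all derivatives.
\end{proof}

\section{Uniform bounds on moments}\label{s:mom}

In this section, constants may depend on $\gamma$, $k$, and $f_{\rm in}$.

\begin{proposition}\label{p:mom}
For every $k$, $\sup_{t\ge0}\int\vv^kf(t)\lesssim1$. Moreover, for every interval $I$,
\begin{equation}\label{e:extra}
\cI(\vv^2,1)+\mathsf t(\vv^2)+\mathsf t(\vv^2v_1)+\int_I\vv^6\dd\fm\lesssim1+|I|.
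\end{equation}
\end{proposition}

Write $v=y+r\sigma$ and $v_*=y-r\sigma$ with $\sigma\in\mathbb S^2$, and let $F=ff_*$. On each \emph{collision sphere} (fixed $y$ and $r$), $F$ is even in $\sigma$. We have
\[
D(f)=2\iint|z|^\gamma\frac{|\nabla_\sigma F|^2}F\dd v\dd v_*,\qquad \int Q(f,f)\varphi\dd v=\iint F\,\cL\varphi\dd v\dd v_*,
\]
where $\cL\varphi(v,v_*)=\tr(a(z)D^2\varphi(v))-4|z|^\gamma z\cdot\nabla\varphi(v)=4|z|^\gamma\Delta_\sigma[\varphi(y+r\sigma)]$. The even part of $\cL\varphi$ has mean zero on the sphere and is $O(|z|^{\gamma+2}\sup_{B_r(y)}|D^2\varphi|)$. By Lemma \ref{l:sphere}(c) and Cauchy--Schwarz,
\begin{equation}\label{e:near}
\Big|\int F\cL\varphi\dd\sigma\Big|\lesssim\sup_{B_r(y)}|D^2\varphi|\,\Big(\int|z|^\gamma\frac{|\nabla_\sigma F|^2}F\dd\sigma\Big)^{1/2}\Big(\int|z|^{\gamma+2}z_1^2F\dd\sigma\Big)^{1/2}.
\end{equation}

For $k\ge6$ and $L\ge0$, let $\Phi=\Phi_{k,L}=\vv^{k+10}(L^2+\vv^2)^{-5}$. Uniformly in $L$, we have $|D^j\Phi|\lesssim\Phi\vv^{-j}$. Also $\Phi\vv^{-6}$ is radially nondecreasing.

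\begin{lemma}\label{l:mom}
For $I=[t_1,t_2]$, uniformly in $L$,
\[
\sup_{t\in I}\int f(t)\Phi+\int_{I\times\T}f\Phi\vv^{-4}\lesssim\int f(t_1)\Phi+(1+|I|)\Phi(0).
\]
For $\Phi=\vv^6$, the right-hand side also bounds the left-hand side of \eqref{e:extra}.
\end{lemma}

\begin{proof}
By \eqref{e:basic}, $I$ is the union of a bounded number of intervals on which $\int D(f)\le\eps^2$. We may thus assume this inequality on $I$, with a small $\eps$ chosen below.

\medskip
\noindent{\it Step 1: Decomposition of the pairs.} Call $(v,v_*)$ \emph{near} if $4r\le\langle y\rangle$, and \emph{far} otherwise. Far pairs have $|z|\approx\vv+\vs$. For $R=1,2,4,\dots$, let $\mathcal P_R=\{R\le\max(\langle y\rangle,4r)<2R\}$. All these sets are unions of collision spheres. Let $\eps_R^2$ be the contribution of $\mathcal P_R$ to $\int_{I\times\T}D(f)$, so that $\sum\eps_R^2\le\eps^2$.

If $\Phi=\psi(|v|^2/2)$, then $\cL\Phi=|z|^\gamma\big(-2\psi'(|v|^2-|v_*|^2)+\psi''|v\times v_*|^2\big)$. Hence there is a large $\Lambda$ such that
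\begin{equation}\label{e:povzner}
\cL\Phi(v,v_*)+\cL\Phi(v_*,v)\le-c(\Phi+\Phi_*)|z|^\gamma\qquad\text{if }\vv\ge\Lambda\vs.
\end{equation}
Here we used $|\cL\Phi(v_*,v)|\lesssim|z|^{\gamma+2}\Phi_*\vs^{-2}\lesssim\Lambda^{-4}|z|^\gamma\Phi$. Call a pair \emph{comparable} if $\Lambda^{-1}\le\vv/\vs\le\Lambda$. Near pairs are comparable. Comparable pairs in $\mathcal P_R$ have both velocities in $\{R/(4\Lambda)\le\vv\le3R\}$. Let $\omega_R$ be a cutoff at scale $R$ equal to $1$ on this shell, and let $\chi_R$ be one equal to $1$ on $\supp\omega_R$. Both are supported where $\vv\approx R$.

Let $\Phi_R$ be the value of $\Phi$ at $\vv=R$, and let $\cI_R=\cI(\chi_R,\chi_R)$. With all integrals over $I\times\T$, define
\begin{gather*}
X=\mathsf m(\Phi)+\int\Phi\dd\fm+\int_{\rm far}F(\Phi+\Phi_*)|z|^\gamma,\qquad Z=\int f\Phi\vv^{\gamma-2}(1+v_1^2),\\
\mathcal B=\sum_R\Phi_RR^{\gamma-2}\cI_R,\qquad \mathcal J=\sum_R\Phi_RR^{\gamma/2-1}\eps_R\,\cI_R^{1/2}.
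\end{gather*}
These are finite because $f$ decays rapidly.

\medskip
\noindent{\it Step 2: The collision terms.} Suppose $|D^j\varphi|\lesssim\Phi\vv^{-j}$ for $j\le2$. By \eqref{e:near}, near pairs contribute at most $C\mathcal J$ to the $L^1_{t,x}$ norm of $\int Q(f,f)\varphi\dd v$. For far pairs, $|\cL\varphi|\lesssim|z|^{\gamma+2}\Phi\vv^{-2}\lesssim(\Phi+\Phi_*)|z|^\gamma$. Thus
\begin{equation}\label{e:tv}
\mathsf t(\varphi)\lesssim X+\mathcal J.
\end{equation}
On far spheres in $\mathcal P_R$ we have $|z|\approx R$. Lemma \ref{l:sphere}(b) with $\omega=\omega_R(v)\omega_R(v_*)$ shows that the integral of $F$ over the comparable far pairs in $\mathcal P_R$ is at most $C(R^{-2}\cI_R+R^{-1-\gamma/2}\eps_R\cI_R^{1/2})$. Testing the equation with $\Phi$, and using \eqref{e:povzner} for the pairs that are not comparable, we obtain
\begin{equation}\label{e:X}
X\lesssim\int f(t_1)\Phi+\mathcal B+\mathcal J.
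\end{equation}

\medskip
\noindent{\it Step 3: The interaction terms.} By \eqref{e:basic}, $(\mathsf m+\mathsf t)(v_1^j)\lesssim1$ for $j=0,1$. So \eqref{e:torus} gives $\cI(1,1)\lesssim1+|I|$.

Next let $w=\Phi\vv^{\gamma-2}$. The bounds on mass, energy, and entropy imply $\int f_*z_1^2\dd v_*\dd x\gtrsim1+v_1^2$, so $Z\lesssim\tilde\cI(w,1)$. Splitting into far and near pairs gives $\cI(w,1)\lesssim X+\mathcal B$. By \eqref{e:torus} and \eqref{e:tv},
\begin{equation}\label{e:Z}
Z+\cI(w,1)\lesssim X+\mathcal B+\mathcal J.
\end{equation}
Finally, \eqref{e:torus} gives $\cI_R\lesssim\mathsf m(\chi_R)V_R$, where
\[
V_R=\int f\chi_Rv_1^2+R\,\mathsf m(\chi_R)+R\,\mathsf t(\chi_R)+\mathsf t(\chi_Rv_1),\qquad \mathsf m(\chi_R)\lesssim\min(R^{-2},X/\Phi_R).
\]
Apply \eqref{e:tv} to $\Phi_R\chi_R$ and $\Phi_R\chi_Rv_1/R$. Since $\sum R^{\gamma-1}<\infty$,
\begin{equation}\label{e:V}
\mathcal V:=\sum_R\Phi_RR^{\gamma-2}V_R\lesssim Z+X+\mathcal J.
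\end{equation}

\medskip
\noindent{\it Step 4: Closing the estimate.} By Cauchy--Schwarz, $\mathcal J\lesssim\eps(X\mathcal V)^{1/2}$. Using $\cI_R\le\cI(1,1)$ for $R\le R_0$, we also have $\mathcal B\le C_{R_0}\Phi(0)(1+|I|)+CR_0^{-2}\mathcal V$. For small $\eps$ and large $R_0$, the inequalities \eqref{e:X}--\eqref{e:V} therefore bound $X+Z+\mathcal B+\mathcal J+\cI(w,1)$ by the right-hand side of the lemma. Since $\gamma-2\ge-4$, the first claim follows. The second follows from \eqref{e:tv} and $\vv^2\le\vv^{6+\gamma-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:mom}]
Let $k\ge10$, $Y=1+\sup_{t\le T}\int\vv^kf(t)$, $L\ge1$, and $t\le T$. We claim there is $t'\in[t-L^5,t]$ with
\[
\int f(t')\Phi_{k-4,L}\lesssim L^{-5}Y.
\]
If $t\le L^5$, take $t'=0$ and use $\Phi_{k-4,L}\le L^{-10}\vv^{k+6}$. Otherwise, apply Lemma \ref{l:mom} on $[t-L^5,t]$ with the weight $\Phi_{k,L}\le\vv^k$, noting that $\Phi_{k,L}(0)\le L^{-10}$ and $\Phi_{k,L}\vv^{-4}=\Phi_{k-4,L}$.

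Lemma \ref{l:mom} on $[t',t]$ gives the same bound at time $t$. Hence $\int_{L\le\vv\le2L}\vv^kf(t)\lesssim Y/L$. Summing over dyadic $L\ge L_0$ gives $Y\lesssim L_0^k+Y/L_0$, so $Y\lesssim1$ independently of $T$. Now \eqref{e:extra} follows from Lemma \ref{l:mom}.
\end{proof}

\section{The $\eps$-regularity criterion: Theorem \ref{t:eps}}\label{s:eps}

We write $f$ for $f_\tau$. Because $\gamma>-2$, the exponent $\kappa=1-\frac5{3(3-\gamma)}$ satisfies $|\gamma|/3<\kappa<2/3$. Fix $\alpha$ with $1/3<\alpha<\min(1/2,1-\kappa)$, and set
\[
K=\tau^{-1/(1-\alpha)},\qquad\lambda=\tau^\eta,\qquad s=4+10/\eta.
\]
The exponent of $K$ lies strictly between $-2$ and $-3/2$. Also $\gamma/(1-\alpha)>-3$, and $\tau K^\kappa=\tau^{3\eps}$ for some $\eps=\eps(\gamma)\in(0,1/3)$.

Given $u\in(0,\tau]$, let $R=u^{-\eta}$. We write $A\la B$ if $A\le CR^{C'}B$, where $C'$ depends only on $\gamma$, and $C$ only on $\gamma$ and $\eta$. We choose $N$ first, then $\eta$, then $\tau_0$. Thus any factor $u^c$ with $c=c(\gamma)>0$ absorbs the implied constant.

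By \eqref{e:hyp}, large velocities are negligible:
\begin{equation}\label{e:tail}
\int_{S_4}\1_{|v|\ge R}\vv^3f\le u^{10}.
\end{equation}
Define the degenerate set and the local Fisher information by
\[
E=\big\{(t,x):|\{v\in B_1:\lambda/4\le f\le4K\}|<1\big\},\qquad J=\int_{\square_R}\big(|\nabla_v\sqrt f|^2+f\big)\dd v.
\]
On $E$, the set where $f<\lambda/4$ or $f>4K$ has measure at least $3$ in $B_1$. By Lemma \ref{l:fisher} and the Sobolev inequality,
\begin{equation}\label{e:J}
I\la\bar a\ \text{ on }E^c\times\square_R,\qquad\int_{S_4\setminus E}J\la1,\qquad\|f\|_{L^3(\square_R)}\lesssim J.
\end{equation}

\subsection{The bounded part of the solution}

The right-hand side of Lemma \ref{l:upper} leads to the weight
\[
w=\vv^3+\tau\vv^2\cC[f\wedge K\phi].
\]
Pointwise we only have $w\lesssim\tau^{-1}\vv^3$. The next lemma shows that the second term in $w$ is nevertheless small when it is integrated against a function with controlled $\|\cdot\|_*$ norm.

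\begin{lemma}\label{l:bath}
With $u=\tau$, and for every $G\ge0$ supported in $S_2\times\R^3$,
\[
\int G\,\cC[f\wedge K\phi]\la K^\kappa\|G\|_*,\qquad\text{and}\qquad\int_{S_2}wf\1_{\xi>K}\la K^{-2/3}.
\]
\end{lemma}

\begin{proof}
{\it Step 1: The set $E$.} Let $\zeta$ be a cutoff equal to $1$ on $S_3$ and supported in $S_4$. Testing the equation with $\zeta\vv^2$ bounds $\int\zeta\vv^2\dd\fm$, so $\|\zeta f\|_*\la1$. Let $d$ be as in Lemma \ref{l:lower}, with $p=\theta=1$ and with $\chi$ equal to $1$ on $B_1$ and supported in $B_2$. By \eqref{e:hyp}, $\|d\|_*\la\tau$. So \eqref{e:thin}, with $G'=d+\zeta f/K$, gives
\begin{equation}\label{e:E}
\int_EG\la\tau\|G\|_*\qquad\text{if }G\text{ is supported in }S_3\times\R^3.
\end{equation}

\medskip
\noindent{\it Step 2: Induction on the level.} Let $j_*=\lceil2/\eps\rceil$, $A_j=\min(K,\tau^{-j\eps})$, and $\ell_j=3-j/j_*$. We prove by induction on $j\le j_*$ that
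\begin{equation}\label{e:ind}
\int G\,\cC[f\wedge A_j\phi]\la K^\kappa\|G\|_*\qquad\text{if }G\text{ is supported in }S_{\ell_j}\times\R^3.
\end{equation}
This is clear for $j=0$. Assume it for some $j<j_*$, and let $1\le A\le A_{j+1}$. Take $\zeta=\zeta_0^s$, where the cutoff $\zeta_0$ equals $1$ on $S_{\ell_{j+1}}$ and is supported in $S_{\ell_j}$. Then $|\nabla\zeta|\lesssim R\zeta+R^{1-s}$.

Apply Lemma \ref{l:upper} with $\beta(\xi)=\xi^3/(\xi+A)^2$, and call the truncation $g_A$. Here $f\beta'\le3g_A$ and $h\le2(f\wedge A\phi)\le2\tau^{-\eps}(f\wedge A_j\phi)$. With $\rho=\int_{\square_R}g_A\dd v$, \eqref{e:tail} and \eqref{e:ind} give
\begin{equation}\label{e:gA}
\|\zeta g_A\|_*\la\int\zeta\rho+\tau^{2\eps}\|\zeta g_A\|_*+\tau^8.
\end{equation}
Since $g_A\le f^3/(A\phi)^2$, we have $\rho^{1/3}\la A^{-2/3}J$. Since $g_A\le f$ and $|\nabla_v\log g_A|\lesssim1+|\nabla_v\log f|$, Lemma \ref{l:spread}(c) gives $\rho^3\lesssim J\iint g_A(g_A)_*z_1^2\dd v\dd v_*$. Hence, by \eqref{e:J} and Lemma \ref{l:bony},
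\[
\int_{E^c}\zeta\rho\le\Big(\int_{E^c}\zeta\rho^{3/2}\Big)^{4/7}\Big(\int_{E^c}\zeta\rho^{1/3}\Big)^{3/7}\la\|\zeta g_A\|_*^{4/7}A^{-2/7}.
\]
Insert this and \eqref{e:E} into \eqref{e:gA}, and absorb. The result is
\begin{equation}\label{e:23}
\|\zeta g_A\|_*\la A^{-2/3}.
\end{equation}

Now $f\wedge A_{j+1}\phi\lesssim\phi+\sum g_A\wedge A\phi$, where the sum is over dyadic $A\in[1,A_{j+1}]$. For $V\le1$, split the integral defining $\cC$ according to whether $|z_1|\le V\vs$. Since $|z|^\gamma$ is locally integrable on planes,
\[
\cC[g_A\wedge A\phi]\lesssim AV+V^{\gamma-2}\int(g_A)_*z_1^2\dd v_*.
\]
Take $V=A^{\kappa-1}$, so that $AV=V^{\gamma-2}A^{-2/3}=A^\kappa$. Lemma \ref{l:bony} and \eqref{e:23} now give \eqref{e:ind} for $j+1$.

The case $j=j_*$ is the first claim. For the second, take $A=K$ in the last step of the induction. Then $f\1_{\xi>K}\le4g_K$, and $\int\zeta wg_K\la\|\zeta g_K\|_*+\tau^8$ as in \eqref{e:gA}.
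\end{proof}

\subsection{The iteration}

Let $r_k=1+2^{-k}$, $K_k=(2-2^{-k})K$, and $S^k=S_{r_k}$. Define
\[
\Gamma_k^+=f\1_{\xi>K_k},\qquad\Gamma_k^-=\1_{\{|v|<r_k,\ f<r_k\lambda/2\}},\qquad\Gamma_k=\Gamma_k^++\Gamma_k^-,\qquad\cE_k=\int_{S^k}w\Gamma_k.
\]

\begin{lemma}\label{l:step}
There are $\vartheta>0$ and $N$, depending only on $\gamma$, such that if $\cE_k\le u\le\tau$ and $2^k\le R$, then $\cE_{k+3}\la u^{1+2\vartheta}$.
\end{lemma}

\begin{proof}
{\it Step 1: A quadratic estimate.} Let $\zeta$ equal $1$ on $S^{k+1}$ and be supported in $S^k$. Let $\chi$ equal $1$ on $B_{r_{k+1}}$ and be supported in $B_{r_k}$. Apply Lemma \ref{l:upper} with $\beta''=K^{-1}\1_{(K_k,K_k+K)}$, for which $g\le f\beta'\le\Gamma_k^+$ and $h\le3(f\wedge K\phi)$. Apply Lemma \ref{l:lower} with $p=1$ and $\theta=r_k/2$, using $\cA\lesssim\cC[f\wedge K\phi]+\cC[\Gamma_k^+]$. With $G=\zeta g+d$, we find
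\begin{equation}\label{e:G}
\|G\|_*+\tau\int\zeta|\nabla_v(\chi W)|_{\bar a}^2\la u,\qquad\Gamma_{k+1}\la G\ \text{ on }S^{k+1}\times\R^3.
\end{equation}
Let $\iota=\iint\Gamma_{k+1}(\Gamma_{k+1})_*z_1^2\dd v\dd v_*$. On $E$, $\Gamma_{k+1}\ge1$ on a subset of $B_1$ of measure $3$. So Lemmas \ref{l:bony} and \ref{l:spread}(a) give
\begin{equation}\label{e:quad}
\int_{S^{k+1}}\iota\la u^2,\qquad\int_{S^{k+1}\cap E}\Gamma_{k+1}\la u^2.
\end{equation}
Let $\rho=\int_{\square_R}\Gamma^+_{k+2}\dd v$. The function $\tilde g=(\sqrt f-\sqrt{K_{k+1}\phi})_+^2$ satisfies $\Gamma^+_{k+2}\la\tilde g\le\Gamma_{k+1}$. Applying Lemma \ref{l:spread}(c) to it gives $\rho^3\la\iota J$, and hence
\begin{equation}\label{e:32}
\int_{S^{k+1}\setminus E}\rho^{3/2}\la u.
\end{equation}

\medskip
\noindent{\it Step 2: Dissipation at high levels.} Let $L=u^{-2}\ge4K$. Apply Lemma \ref{l:upper} again, with a cutoff between $S^{k+3}$ and $S^{k+2}$, and with
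\[
\beta''(\ell)=c\,\tau^{-1}\ell^{\alpha-2}\1_{(K_{k+2},L)}(\ell).
\]
Since $K^{1-\alpha}=\tau^{-1}$, the normalization $\beta'(\infty)=1$ gives $c\approx1$. Now $g\le f\beta'\le\Gamma^+_{k+2}$, and
\[
h\lesssim f\wedge K\phi+\tau^{-1}h',\qquad h'=\phi\,(\xi\wedge L)^\alpha\1_{\xi>K_{k+2}}.
\]
We have $h'\le L^\alpha\phi$ and $h'\le\phi^{1-\alpha}(\Gamma^+_{k+2})^\alpha$. Since $\gamma/(1-\alpha)>-3$ and $\alpha<1/2$, H\"older's inequality gives $\cC[h']\lesssim(L\wedge\int\Gamma^+_{k+2}\dd v)^\alpha$. Using \eqref{e:tail},
\[
\int_{S^{k+2}}\vv^2\Gamma^+_{k+2}\cC[h']\la\int_{S^{k+2}}\rho\,(L\wedge\rho)^\alpha+L^\alpha u^{10}\la u.
\]
In the last step, the part over $E$ is $\la L^\alpha u^2\le u$ by \eqref{e:quad}, and off $E$ we used $\rho^{1+\alpha}\le\rho+\rho^{3/2}$ and \eqref{e:32}.

So the right-hand side of Lemma \ref{l:upper} is $\la u$. On its left-hand side, the factor $\tau$ cancels the factor $\tau^{-1}$ in $\beta''$. Let
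\[
Z=\big((\xi\wedge L)^{\alpha/2}-K_{k+2}^{\alpha/2}\big)_+,\qquad Y=\|Z\|^2_{L^6(\square_R)}.
\]
Since $Z^2\la\Gamma_k$ on $\square_R$, \eqref{e:J} and the Sobolev inequality give
\begin{equation}\label{e:Y}
\int_{S^{k+3}\setminus E}Y\la u.
\end{equation}

\medskip
\noindent{\it Step 3: The superlinear gain.} In this step, integrals in $(t,x)$ are over $S^{k+3}\setminus E$ unless indicated. Split $\Gamma^+_{k+3}\1_{\square_R}$ into the parts where $\xi\le L$ and where $\xi>L$. Call their velocity integrals $\rho_1$ and $\rho_2$; both are at most $\rho$.

The first part is $\la Z^{2/\alpha}$, so its $L^p_v$ norm is $\la Y^{1/\alpha}$, where $p=3\alpha>1$. By Lemma \ref{l:spread}(b), $\rho_1^{2+2p'}\la\iota\,Y^{2p'/\alpha}$. Let $\delta=(1+2p'/\alpha)^{-1}$ and $q=(2+2p')\delta<1$. Then, by \eqref{e:quad} and \eqref{e:Y},
\[
\int\rho_1^q\la\int\iota^\delta Y^{1-\delta}\la u^{1+\delta}.
\]
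For the second part, $\rho_2\la L^{-2}J^3$, so $\int\rho_2^{1/3}\la u^{4/3}$. Interpolating each of these with \eqref{e:32} gives $\int(\rho_1+\rho_2)\la u^{1+\vartheta_1}$ for some $\vartheta_1=\vartheta_1(\gamma)\in(0,2/11]$.

Next let $\rho_3=\int\Gamma^-_{k+1}\dd v$. We have $\rho_3^{1/3}\la\|\chi W\|_{L^6}^2$, so $\int\rho_3^{1/3}\la u/\tau$ by \eqref{e:G}. Also $\rho_3^4\lesssim\iota$ by Lemma \ref{l:spread}(a). Therefore $\int\rho_3\la(u/\tau)^{9/11}u^{4/11}$. Adding the contributions of $E$ and of large velocities from \eqref{e:quad} and \eqref{e:tail}, we get
\begin{equation}\label{e:gain}
\int_{S^{k+3}}\vv^3\Gamma^+_{k+3}\la u^{1+\vartheta_1},\qquad\int_{S^{k+3}}\Gamma^-_{k+3}\la\tau^{-1}u^{1+\vartheta_1}.
\end{equation}

\medskip
\noindent{\it Step 4: Removing the powers of $\tau$.} If $u\le\tau^{4/\vartheta_1}$, then \eqref{e:gain} and $w\lesssim\tau^{-1}\vv^3$ give $\cE_{k+3}\la\tau^{-2}u^{1+\vartheta_1}\le u^{1+\vartheta_1/2}$.

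Suppose instead that $u>\tau^{4/\vartheta_1}$, and let $N=8/\vartheta_1$. By \eqref{e:hyp}, $\int_{S^{k+3}}\Gamma^-_{k+3}\le\tau^N\le u^2$. By Lemma \ref{l:bath}, \eqref{e:G}, and \eqref{e:tail},
\[
\tau\int_{S^{k+3}}\vv^2\Gamma_{k+3}\,\cC[f\wedge K\phi]\la\tau K^\kappa u+u^9\la\tau^{3\eps}u\le u^{1+3\eps\vartheta_1/4}.
\]
Together with the first bound in \eqref{e:gain}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:eps}]
By Lemma \ref{l:bath} and \eqref{e:hyp}, $\cE_0\la K^{-2/3}+\tau^{N-1}$ with $R=\tau^{-\eta}$. Both terms are powers of $\tau$ with exponent greater than $1$, so $\cE_0\le\tau$. Let $u_j=\tau^{(1+\vartheta)^j}$. For small $\tau_0$ we have $8^j\le u_j^{-\eta}$ for all $j$, and Lemma \ref{l:step} gives $\cE_{3j}\le u_j$ by induction. Letting $j\to\infty$, we find $\frac\lambda2\1_{B_1}\le f\le2K\phi\le\tau^{-2}\phi$ on $S_1\times\R^3$.
\end{proof}

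\section{Compactness and lower bounds}\label{s:vac}

\subsection{Passing to the limit}

\begin{lemma}\label{l:compact}
Any sequence of time translates of the $f^n$, with $n\to\infty$, has a subsequence that converges almost everywhere and in $L^1_{\rm loc}(\dd t;L^1(\vv^k\dd x\dd v))$ for all $k$. There is $s_0\in(0,1)$ such that, if $f$ is the limit and $H=f/(1+f)$, then on compact sets
\begin{equation}\label{e:nik}
\|H(\cdot+h)-H\|_{L^1}\le C|h|^{s_0}\qquad\text{for small }h\in\R^5.
\end{equation}
\end{lemma}

\begin{proof}
The function $H^n=f^n/(1+f^n)$ satisfies \eqref{e:ren} for $\delta=1$ with equality, up to a measure bounded by $\fm^n$. The coefficients are bounded in $L^1_{\rm loc}$. Testing with a cutoff shows that the last term of \eqref{e:ren}, and hence $|\nabla_vH^n|^2_{\bar a}$, is bounded in $L^1_{\rm loc}$.

Where $\int_{B_\varrho}H^n\dd v\ge\eps$, Lemma \ref{l:fisher}(a) gives $\bar a\gtrsim\eps^3I$ on $B_\varrho$. So a translation by $h$ in $v$ changes $H^n$ by at most $C(\eps+|h|\eps^{-3/2})$ in $L^1_{\rm loc}$. For the best $\eps$ this is $C|h|^{2/5}$.

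Next, $\cT H^n$ is a sum of $v$-derivatives of order at most two of locally bounded measures. Such measures are bounded in $W^{-1/2,p}_{\rm loc}$ for some $p>1$. The averaging lemma of DiPerna--Lions--Meyer \cite{DLM} gives $\|\int H^n\varphi\dd v\|_{W^{s_1,1}_{\rm loc}}\le C\|\varphi\|_{C^m}$ for test functions $\varphi$ supported in a fixed ball, with absolute $s_1>0$ and $m$. Take for $\varphi$ a mollifier whose scale is a small power of $|h|$. This proves \eqref{e:nik} for $H^n$, uniformly in $n$. Almost everywhere convergence of a subsequence follows, and \eqref{e:basic} and Proposition \ref{p:mom} upgrade it as claimed.
\end{proof}

From now on, $f$ is the limit of a fixed subsequence of the $f^n$. By \eqref{e:basic} and Proposition \ref{p:mom}, we may assume that the following measures on $(0,\infty)\times\T$ converge weakly on compact sets:
\[
D(f^n)\rightharpoonup\mathcal D,\qquad D(f^n)+\int\vv^sf^n\dd v+\sum_{j=0,1}|\mathsf r_j(\vv^2f^n)|\rightharpoonup\mathcal M.
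\]
The measure $\mathcal D$ has finite total mass.

\begin{lemma}\label{l:pos}
For almost every $(t,x)$, $f(t,x,\cdot)$ is not identically zero.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:lower} with $\tau=\theta=\lambda=1$, so that $W=(1-(f^n)^p)_+$. It gives $\int\zeta\chi^2|\nabla_vW^{3/2}|^2_{\bar a}\le Cp$. Let $n\to\infty$ and then $p\to0$, so that $W\to\omega:=\1_{\{f=0\}}$. At almost every $(t,x)$ with $f(t,x,\cdot)\not\equiv0$, the matrices $\bar a^{f^n}$ are bounded below on balls for large $n$. By Fatou's lemma and the Poincar\'e inequality, $\omega(t,x,\cdot)$ is constant at such points, hence zero.

Thus $\omega$ is independent of $v$, and $\bar a^f\omega$ and $\bar b^f\omega$ vanish. The limit of \eqref{e:W} is therefore $(\partial_t+v_1\partial_x)\omega\le0$, for every $v_1\in\R$. This forces $\partial_x\omega=0$. Since $f(t)$ has positive mass, $\omega=0$.
\end{proof}

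\subsection{Quantitative positivity at almost every point}

\begin{proposition}\label{p:ae}
For almost every $(t_0,x_0)$, there are arbitrarily small $\tau$ such that $f^n$ satisfies \eqref{e:hyp} for all large $n$.
\end{proposition}

\begin{proof}
Let $H^\eps$ be the mollification of $H$ in $v$ at scale $\eps=\tau^{1/10}$, and let $c=s_0/20$. Almost every $(t_0,x_0)$ has the following three properties: $f(t_0,x_0,\cdot)\not\equiv0$; $\mathcal M((t_0,x_0)+\overline{S_{4\tau}})=O(\tau^2)$; and, for each integer $\varrho$ and all small dyadic $\tau$,
\begin{equation}\label{e:leb}
\int_{S_4\times B_{\varrho+1}}\big|H(t_0+\tau t,x_0+\tau x,v)-H^\eps(t_0,x_0,v)\big|\le\tau^c.
\end{equation}
The last one follows from \eqref{e:nik} and the Borel--Cantelli lemma.

Fix such a point; constants may now depend on it. Only three scales $\tau$ will be used, so we may take $n$ large depending on all of them. At scale $\tau$ we write $f$ for $f^n_\tau$. The bound on $\mathcal M$ gives
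\begin{equation}\label{e:good}
\int_{S_4}\Big(D(f)+\int\vv^sf\dd v\Big)\lesssim1,\qquad\|\zeta_0\vv^2f\|_*\lesssim1,
\end{equation}
where $\zeta_0$ is a cutoff between $S_3$ and $S_4$. In particular, the first condition in \eqref{e:hyp} holds for all small $\tau$. In Steps 1--5, $\tau$ is small and dyadic.

\medskip
\noindent{\it Step 1: Ellipticity off a thin set.} Choose an integer $\varrho\ge2$ and $\lambda_0,c_0>0$ such that, for small $\eps$, the set $\{v\in B_\varrho:H^\eps(t_0,x_0,v)>3\lambda_0\}$ has measure at least $2c_0$. Let $\chi$ equal $1$ on this set and be supported in $B_{\varrho+1}\cap\{H^\eps(t_0,x_0,\cdot)\ge2\lambda_0\}$, with $\|\chi\|_{C^2}\lesssim\eps^{-2}$. By \eqref{e:leb} and Lemma \ref{l:lower}, the function $\zeta_0\chi^2(1-f/\lambda_0)_+^2$ has $\|\cdot\|_*$ norm at most $C(\tau^c+\tau\eps^{-4})\lesssim\tau^c$. Let
\[
E=\big\{(t,x)\in S_3:|\{v\in B_\varrho:f\ge\lambda_0/2\}|<c_0\big\}.
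\]
By \eqref{e:thin} and Lemma \ref{l:fisher}(a),
\begin{equation}\label{e:E2}
\int_EG\lesssim\tau^c\|G\|_*,\qquad\text{and}\qquad\bar a\gtrsim I\ \text{ on }(S_3\setminus E)\times B_{\varrho+3}.
\end{equation}

\medskip
\noindent{\it Step 2: The term $\cA$.} Let $d$ and $\cU$ be as in Lemma \ref{l:lower}, with $d$ supported in $S_3\times B_{\varrho+3}$. We claim that
\begin{equation}\label{e:A}
\tau\int d\,\cA\lesssim\tau^{1/4}\cU.
\end{equation}
Let $\delta=\tau^{1/4}$. Pairs with $|z|\le\delta$ contribute at most $C\delta\tau\int\bar cd\lesssim\delta\,\cU$. For the other pairs, $|z|^{\gamma+1}\le\delta^{-1}|z|^{\gamma+2}$. Let $U=\chi W$, and apply Lemma \ref{l:sphere}(a) to $U^2$ on the spheres centered at $v_*$:
\[
\int_{|z|\ge\delta}|z|^{\gamma+2}U^2\dd v\lesssim\delta^{-2}\!\int z_1^2U^2\dd v+\Big(\int\vs^2z_1^2U^2\dd v\Big)^{1/2}\Big(\int\nabla U\cdot a(z)\nabla U\dd v\Big)^{1/2}.
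\]
Multiply by $\zeta f_*$ and integrate. By Lemma \ref{l:bony} and \eqref{e:good}, these pairs contribute at most $C\tau\delta^{-1}(\delta^{-2}+\tau^{-1/2})\,\cU$. This proves \eqref{e:A}.

\medskip
\noindent{\it Step 3: An iteration.} Fix $p$, $\lambda$, and $\varrho'\in\{\varrho,\varrho+2\}$. Let $M=\lceil\tau^{-c/8}\rceil$ and $\Omega_j=S_{2-j/M}\times B_{\varrho'+1-j/M}$. For $0\le j<M$, define $W_j$, $d_j$, and $\cU_j$ as in Lemma \ref{l:lower}, with $\theta=1-j/(2M)$ and with cutoffs $\zeta_j\chi_j$ between $\Omega_{j+1}$ and $\Omega_j$. Suppose that, for $j<M-1$,
\begin{equation}\label{e:contract}
\int_{\Omega_{j+1}}\1_{E^c}W_{j+1}^2\lesssim M^3\tau\,\cU_j.
\end{equation}
Then Lemma \ref{l:lower}, \eqref{e:E2}, and \eqref{e:A} give $\cU_0\lesssim M^4$ and $\cU_{j+1}\le CM^7\tau^c\,\cU_j\le\cU_j/4$. Since $W_{M-1}\ge1/4$ where $(f/\lambda)^p\le1/4$, we conclude, using \eqref{e:A} once more, that
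\begin{equation}\label{e:small}
\int_{S_1\times B_{\varrho'}}\1_{\{f\le4^{-1/p}\lambda\}}(1+\cA)\le\exp(-\tau^{-c/8}).
\end{equation}

\medskip
\noindent{\it Step 4: The first scale.} Take $\tau=\tau_1$, $p=\tau_1^2$, $\lambda=\lambda_0/2$, and $\varrho'=\varrho+2$. Off $E$, $W_j$ vanishes on a subset of $B_\varrho$ of measure $c_0$. Since $W_{j+1}^2\le(2M)^3W_j^3$, the Poincar\'e inequality for $W_j^{3/2}$ bounds the left-hand side of \eqref{e:contract} by $CM^3(p/\tau)\,\cU_j$. So \eqref{e:small} holds, at the level $\lambda_1=4^{-1/\tau_1^2}\lambda_0/2$.

\medskip
\noindent{\it Step 5: The second scale.} The measure obtained in Step 4 is not yet small compared with $\lambda_1$. Take $\tau=\tau_2=\tau_1^m$, with an integer $m\ge24/c$. In the new variables, Step 4 gives
\[
\int_{S_4\times B_{\varrho+2}}\1_{\{f\le\lambda_1\}}(1+\cA)\le\tau_2^{-2}\exp(-\tau_1^{-c/8})\le\tau_2^{10}.
\]
Let $\chi$ be a cutoff between $B_{\varrho+1}$ and $B_{\varrho+2}$. By Lemma \ref{l:lower}, $\|\zeta_0\chi^2(1-f/\lambda_1)_+^2\|_*\lesssim\tau_2^{10}$.

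Now run Step 3 with $p=1$, $\lambda=\lambda_1/2$, and $\varrho'=\varrho$. Let $E'$ be the set of $(t,x)\in S_3$ at which $|\{v\in B_{\varrho+1}:f<\lambda\}|\ge\tau_2^3$. By \eqref{e:thin}, $\int_{E'}d_j\lesssim\tau_2\,\cU_j$. Off $E\cup E'$, the H\"older and Sobolev inequalities give
\[
\int(\chi_jW_j)^2\dd v\lesssim\tau_2^2\int|\nabla_v(\chi_jW_j)|^2_{\bar a}\dd v.
\]
Hence \eqref{e:contract} holds, and \eqref{e:small} gives $|\{f\le\lambda_1/8\}\cap(S_1\times B_2)|\le\exp(-\tau_1^{-3})$.

\medskip
\noindent{\it Step 6: Conclusion.} Take $\tau=\exp(-\tau_1^{-5/2})$. If $\tau_1$ is small, then $4\tau\le\tau_2$, $\tau^\eta\le\lambda_1/8$, and $\tau^{-2}\exp(-\tau_1^{-3})\le\tau^N$. So the second condition in \eqref{e:hyp} holds at this scale.
\end{proof}

\section{Large times and the proof of Theorem \ref{t:main}}\label{s:end}

By \eqref{e:basic}, \eqref{e:extra}, and interpolation, $\int_I\vv^2\dd\fm^n\to0$ for every bounded interval $I$. Hence the local conservation laws pass to the limit, as do the bounds of Proposition \ref{p:mom}. This proves (iv), and $f(t)$ has the mass, momentum, and energy of $f_{\rm in}$.

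\begin{lemma}\label{l:late}
As $T\to\infty$, $f(T+\cdot)\to\mu$ in $L^1_{\rm loc}(\dd t;L^1(\vv^k\dd x\dd v))$ for every $k$.
\end{lemma}

\begin{proof}
Let $T_j\to\infty$. Since $\mathcal D$ is finite, there are $n_j\to\infty$ such that
\[
\int_{T_j/2}^{2T_j}\Big(\|f^{n_j}-f\|_{L^1_{x,v}}+\int_\T D(f^{n_j})\dd x\Big)\dd t\to0.
\]
By Lemma \ref{l:compact}, a subsequence of $f^{n_j}(T_j+\cdot)$ converges to some $f_\infty$ on $\R\times\T\times\R^3$. It suffices to show that $f_\infty=\mu$.

By lower semicontinuity of $D$, for almost every $(t,x)$ the product $f_\infty(f_\infty)_*$ is constant on almost every collision sphere. By Boltzmann's characterization of equilibria (see \cite{V2}), $f_\infty(t,x,\cdot)$ is a Maxwellian or zero. By \eqref{e:near} and \eqref{e:extra}, for a test function $\varphi(v)$ and a unit interval $I$,
\[
\int_{I\times\T}\Big|\int Q(f^n,f^n)\varphi\dd v\Big|\le C_\varphi\Big(\int_{I\times\T}D(f^n)\Big)^{1/2}.
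\]
Hence $\cT f_\infty=0$, that is, $f_\infty=F_0(x-tv_1,v)$.

Approximate $F_0$ by trigonometric polynomials in $x$ and use the Riemann--Lebesgue lemma. This shows that the mass, momentum, and energy densities of $f_\infty(t)$ converge in $L^1(\T)$ to those of $\mu$ as $t\to\infty$. Since $f_\infty(t)$ is a local Maxwellian, Scheff\'e's lemma gives $\|f_\infty(t)-\mu\|_{L^1}\to0$. This norm is constant under free transport, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(i) Call a point \emph{regular} if, for some $\lambda,K>0$, we have $\lambda\1_{B_1}\le f^n\le K\phi$ in a fixed neighborhood of it for all large $n$. Let $\Sigma$ be the set of the remaining points. It is closed, and it is null by Proposition \ref{p:ae} and Theorem \ref{t:eps}. Near a regular point, $\fm^n=0$ once $n>K$. So Lemma \ref{l:smooth} applies to $f^n$ uniformly in $n$, and $f^n\to f$ smoothly there.

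(ii) Fix $\tau\le\tau_0$ so small that $\mu\ge2\tau^\eta$ on $B_2$ and $|S_4|\int\vv^s\mu\dd v\le\tau^{-\eta}/2$. By Lemma \ref{l:late} and the finiteness of $\mathcal D$, there is $T_*$ such that, at every $(t_0,x_0)$ with $t_0\ge T_*$, \eqref{e:hyp} holds with this $\tau$ for all large $n$. All these points are regular.

(iii) Since $\tau$ is the same at all these points, the bounds of Lemma \ref{l:smooth} are uniform for $t\ge T_*$. Interpolating them with Lemma \ref{l:late} gives the claim.

It remains to check Definition \ref{d:ren}. The $f^n$ satisfy \eqref{e:ren} up to an error bounded by $\fm^n$, which tends to zero. The coefficients converge in $L^1_{\rm loc}$, and $\nabla_vf^n\to\nabla_vf$ almost everywhere by (i). So \eqref{e:ren} passes to the limit by Fatou's lemma.

For continuity in time, let $\varphi(x,v)\ge0$ be a test function and $t'<t$. Then
\[
\int\varphi f^n(t)\ge\int\varphi f^n(t')-C_\delta(t-t')-\frac C{\log n}-C\sup_t\|f^n-H^n_\delta\|_{L^1_{x,v}}.
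\]
By \eqref{e:basic}, the last term tends to zero with $\delta$, uniformly in $n$. Apply this also to $\|\varphi\|_{L^\infty}\chi-\varphi$, where $\chi(v)$ is a cutoff of a large ball. Since the mass is nonincreasing and the energy is bounded, this gives the reverse inequality with an arbitrarily small additional error. By the Arzel\`a--Ascoli and Dunford--Pettis theorems, $f^n(t)\rightharpoonup f(t)$ in $L^1$ for every $t$, $f$ is weakly continuous, and $f(0)=f_{\rm in}$. Finally, the entropy inequality follows from \eqref{e:entropy} by lower semicontinuity, since $\int\log\vv\dd\fm^n\to0$.
\end{proof}

\appendix

\section{Inequalities in the velocity variable}\label{s:app}

\begin{lemma}\label{l:sphere}
Let $F\ge0$ and $\omega$ be Lipschitz functions on $\mathbb S^2$. Then:
\begin{enumerate}
\item[(a)] $\int F\le3\int\sigma_1^2F+\int|\sigma_1||\nabla_\sigma F|$;
\item[(b)] $\int F\omega^2\lesssim\int\sigma_1^2F(\omega^2+|\nabla_\sigma\omega|^2)+\int|\sigma_1||\nabla_\sigma F|\omega^2$;
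\item[(c)] if $F$ is even, there is a constant $\bar F$ with $\int|F-\bar F|\lesssim\int|\sigma_1||\nabla_\sigma F|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $\operatorname{div}_\sigma(\sigma_1\nabla_\sigma\sigma_1)=1-3\sigma_1^2$. For (b), apply (a) to $F\omega^2$ and use Young's inequality. For (c), let $\bar F$ be the common mean of $F$ on the two caps $\{\pm\sigma_1>1/2\}$. Apply (a) to $|F-\bar F|$. Off the caps $1-3\sigma_1^2\ge1/4$, and on each cap we use the Poincar\'e inequality.
\end{proof}

\begin{lemma}\label{l:spread}
Let $G\ge0$ and $R\ge1$, and set $\rho=\int_{\square_R}G$ and $\iota=\iint GG_*z_1^2$.
\begin{enumerate}
\item[(a)] If $G\ge1$ on a subset of $B_\varrho$ of measure $m$, then $\int G_*z_1^2\dd v_*\ge c_\varrho m^3$ for every $v$.
\item[(b)] If $p>1$ and $p'$ is its conjugate exponent, then $\rho^{2+2p'}\le C_pR^4\,\iota\,\|G\|_{L^p(\square_R)}^{2p'}$.
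\item[(c)] $\rho^3\lesssim\iota\int_{\square_R}(|\nabla\sqrt G|^2+G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If every slab $\{|v_1-\ell|\le V\}$ carries at most half of the mass $\rho$, then $\int G_*z_1^2\dd v_*\ge\rho V^2/2$ for every $v$, and $\iota\ge\rho^2V^2/2$. For (a), apply this to the indicator of the set, with $V=c_\varrho m$. For (b), H\"older's inequality allows $V=cR^{-2}(\rho/\|G\|_{L^p})^{p'}$. For (c), let $J$ be the integral on the right. The $v_1$-marginal of $G\1_{\square_R}$ is bounded by $\int_{\square_R}(G+|\partial_1G|)\lesssim\sqrt{\rho J}$, so we may take $V=c\sqrt{\rho/J}$.
\end{proof}

\begin{lemma}\label{l:fisher}
{\rm (a)} If $g\ge0$, and $g\ge\lambda$ on a subset of $B_\varrho$ of measure $m$, then $\bar a^g\ge c_\varrho\lambda m^2\vv^\gamma I$.

{\rm (b)} If $g$ is smooth and positive and $|\{v\in B_1:\lambda\le g\le K\}|\ge1$, then for $R\ge1$,
\[
\int_{\square_R}|\nabla\sqrt g|^2\lesssim R^8\Big(\lambda^{-1}D(g)+\log^2(K/\lambda)\int g\Big).
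\]
\end{lemma}

\begin{proof}
(a) For a unit vector $e$, we have $e\cdot a(z)e=|z|^\gamma|z\times e|^2$. The set of $v_*\in B_\varrho$ with $|z\times e|^2\le c_\varrho m$ has measure at most $m/2$.

(b) Let $\chi$ be a cutoff between $B_1$ and $B_2$. Let $X=\nabla\log g$ and $\omega=\lambda\chi\1_{\{\lambda\le g\le K\}}\le g$, and set $A=a*\omega$ and $Y=a*(\omega X)$. By (a), $\lambda R^{-2}I\lesssim A\lesssim\lambda R^2I$ on $\square_R$. Since $\omega X=\lambda\chi\nabla\log_+((g\wedge K)/\lambda)$, an integration by parts gives $|Y|\lesssim R^2\lambda\log(K/\lambda)$. By Cauchy--Schwarz,
\[
|AX-Y|^2\le|A|\int g_*\,|a(z)^{1/2}(X-X_*)|^2\dd v_*.
\]
Solve for $X$, multiply $|X|^2$ by $g$, and integrate over $\square_R$.
\end{proof}

\end{document}
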